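\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ii}{\mathrm i}
\newcommand{\inner}[2]{\langle #1,#2\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ord}{ord}

\newtheorem{thm}{Theorem}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}{Remark}

\title[Resonances in finite volume]{Resonances for the Laplacian:\\ locally symmetric spaces of finite volume\\ and arbitrary rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\section*{Introduction}

When it is applied to compactly supported functions, the resolvent $R(z)=(\Delta-z)^{-1}$ of a Laplacian can often be continued across the continuous spectrum. The poles that appear are the resonances. On a locally symmetric space $Y=\Gamma\backslash G/K$ of finite volume they carry arithmetic information: the non-real resonances of the modular surface are the numbers $(1-s^2)/4$, with $s$ a nontrivial zero of the Riemann zeta function. One would like to know how far $R$ can be continued, where its singularities lie, what the residues are, and whether resonances really occur.

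For cusps of rank one this theory is classical \cite{LP,Mu87}. In higher $\mathbb Q$-rank the Eisenstein series were continued by Langlands \cite{La76}. This takes care of the one-parameter families of the continuous spectrum, for which see also \cite{Mu96}. The other families enter $R$ through integrals in several variables, and the polar hyperplanes of the Eisenstein series pinch the domain of integration. To our knowledge the continuation of $R$ beyond a neighborhood of the real axis has remained open, already for $\Gamma=\mathrm{SL}(3,\Z)$. The closest results in higher rank concern $G/K$ itself. Mazzeo and Vasy \cite{MV} and Strohmaier \cite{St} continued its resolvent to a sector, and Hilgert, Pasquale and Przebinda \cite{HPP1,HPP2,HPP3} determined the resonances of most symmetric spaces of rank two. See \cite{Hi} for a survey.

This paper solves the continuation problem for every lattice $\Gamma$, in every rank, on functions, on differential forms and on all other locally homogeneous vector bundles. For each $T>0$ we define a finite set $\Omega(T)\subset\C$, explicitly in terms of the polar hyperplanes of the Eisenstein series. We prove that $R$ continues along every path of length less than $T$ which starts at $-1$ and avoids $\Omega(T)$. So the Riemann surface of $R$ has no natural boundary. At each singular point $\omega$, on each sheet, there is a convergent expansion
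\begin{equation}\label{eq:exp}
R(z)=\sum_{k=0}^{k_0}\ \sum_{m\geq -m_0}A_{m,k}\,(z-\omega)^{m/2}\log^k(z-\omega)
\end{equation}
(Theorem \ref{thm:main}). We call the $A_{m,k}$ with $m<0$ the residue operators, and $\omega$ a resonance if one of them is not zero. We show that every residue operator has finite rank and that its image consists of automorphic forms (Theorem \ref{thm:res}).

Resonances of a new kind occur in every rank. Let $\Gamma$ be the group of integral points of a simply connected Chevalley group of rank $n$, with fundamental weights $\varpi_1,\dots,\varpi_n$ and Weyl vector $\rho$. For \emph{every} $n$-tuple $s_1,\dots,s_n$ of zeros of the Riemann zeta function in the upper half-plane, we prove that
\[
\omega=\inner\rho\rho-\inner\nu\nu,\qquad \nu=s_1\varpi_1+\dots+s_n\varpi_n,
\]
is a resonance, reached by crossing the spectrum once. The completed Eisenstein series with parameter $\nu$ lies in the image of its residue (Theorem \ref{thm:zeta}). For $\mathrm{SL}(3,\Z)$, with roots of length $\sqrt2$, these are the numbers $2-\frac23(s_1^2+s_1s_2+s_2^2)$. No hypothesis on the zeros is needed. For a general lattice we do not decide which points of $\Omega(T)$ are actually singular.

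The guiding idea comes from \cite{HPP3}. There the resolvent is written as the Cauchy transform of a spherical mean, and only the polar factors of the integrand govern the continuation. The remaining factors are put into a holomorphic numerator, where they can at most cancel poles. This reduces the problem to a product of rank-one densities. We use this freedom in the numerator twice. Replacing the Eisenstein series by polynomials leads to a triangular system of differential equations. Multiplying by a well-chosen invariant polynomial leaves only the poles of a product of $n$ factors of rank one.

The residue calculus of \cite{HPP2,HPP3} on a circle is not available in higher dimension. We move the sphere by a vector field tangent to the polar hyperplanes, following the method of \cite{FFLP}. There are infinitely many hyperplanes, at unknown complex positions, and the decisive point is a bound for the flow which does not depend on them. Filtering singularities by the length of paths is the notion of endless continuability from \'Ecalle's resurgence theory \cite{CNP}. For products of functions of orthogonal coordinates, our Proposition \ref{pro:cont} corresponds to the stability of this notion under convolution \cite{CNP,DO,KS}. Expansions like \eqref{eq:exp} for algebraic integrals go back to Nilsson \cite{Ni}. Lemma \ref{lem:ode} is a formula of Schl\"afli type, as in \cite{Ao}, and Proposition \ref{pro:jets} adapts Brieskorn's use of the Jacobian ideal \cite{Br}.

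\section{Preliminaries}

\subsection{General notation}
Let $V$ be a Euclidean space, with unit sphere $S$ and complexification $V_\C$. We extend the inner product bilinearly and put
\[
Q(\lambda)=\inner\lambda\lambda,\qquad |\lambda|^2=\inner\lambda{\bar\lambda},\qquad B_T=\{\lambda\in V_\C:|\lambda|^2<T\}.
\]
A \emph{path} $\gamma:[0,1]\to\C$ consists of finitely many segments and circular arcs. Its length is $|\gamma|$. A family of operators $A(z):L^2_c\to L^2_{\rm loc}$ is called holomorphic if $\chi A(z)\chi$ is holomorphic in the operator norm for every compactly supported cut-off function $\chi$. None of the domains, singular sets or orders of poles below depends on $\chi$, and we omit $\chi$ from the notation.

\subsection{Flats and their centers}
An affine function on $V_\C$ is \emph{admissible} if it has the form
\[
\ell(\lambda)=\inner\alpha\lambda-b\qquad(\alpha\in V\setminus\{0\},\ b\in\C\setminus\R).
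\]
Its zero set is an admissible hyperplane, and does not meet $V$. A \emph{flat} of a family of such hyperplanes is a nonempty intersection of some of them. The space $V_\C$ counts as a flat.

Since the vectors $\alpha$ are real, a flat can be written uniquely as $L=c_L+(V_L)_\C$, where $V_L$ is a subspace of $V$ and $c_L\in(V_L^\perp)_\C$. We call $c_L$ the \emph{center} of $L$. Let $\pi_L$ be the orthogonal projection onto $(V_L)_\C$. Then
\begin{equation}\label{eq:pyth}
Q(\lambda)=Q(c_L)+Q(\pi_L\lambda),\qquad|\lambda|^2=|c_L|^2+|\pi_L\lambda|^2\qquad(\lambda\in L).
\end{equation}

\subsection{The spectral decomposition}
Let $G$ be a connected semisimple Lie group with finite center and no compact factor, $K$ a maximal compact subgroup, $\Gamma$ a lattice and $Y=\Gamma\backslash G/K$. A finite-dimensional unitary representation of $K$ defines a bundle on $Y$. Its sections are $K$-equivariant functions on $\Gamma\backslash G$, so $\Gamma$ may have torsion. Let $\Delta$ be minus the Casimir operator on these sections, plus a constant for which $\Delta\geq0$. On functions and on differential forms we take the constant $0$, which gives the usual Laplacians.

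We use Langlands's theory \cite{La76}. It applies to all lattices \cite{OW}; see \cite{MW,BL} for adelic accounts. Let $j$ run over the pairs consisting of a cuspidal parabolic subgroup, taken up to $\Gamma$-conjugacy and possibly equal to $G$, and an element of an orthogonal eigenbasis of the discrete spectrum of its Levi quotient. Let $V_j$ be the dual of the Lie algebra of the split component, and $n_j=\dim V_j$. Let $E_j(\lambda)$ be the corresponding Eisenstein series with parameter $\ii\lambda$, where $\lambda\in V_{j,\C}$. We discard the series that vanish identically, and define operators of rank at most one by
\[
\Phi_j(\lambda)f=\big(f,E_j(\bar\lambda)\big)_{L^2}\,E_j(\lambda)\qquad(f\in L^2_c).
\]
With suitably normalized bases, the following facts hold.
\begin{enumerate}
\item[(E1)] $E_j$ is a meromorphic family of automorphic forms on $V_{j,\C}$, holomorphic near $V_j$. Its poles lie on a locally finite family of admissible hyperplanes. On each ball, $p_jE_j$ is holomorphic for some product $p_j$ of their equations.
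\item[(E2)] $\Delta E_j(\lambda)=(\mu_j+Q(\lambda))E_j(\lambda)$ with $\mu_j\geq0$. For each $T$, only finitely many $j$ satisfy $\mu_j<T$ (see also \cite{BG}).
\item[(E3)] For every bounded Borel function $h$ with compact support,
\[
h(\Delta)=\sum_j\int_{V_j}h(\mu_j+Q(\lambda))\,\Phi_j(\lambda)\,d\lambda .
\]
\end{enumerate}
The poles of $\Phi_j$ lie on the family $\mathcal H_j$ formed by the polar hyperplanes of $E_j$ and their complex conjugates. We define
\begin{equation}\label{eq:Omega}
\Omega(T)=\big\{\mu_j+Q(c_L):\ L\text{ a flat of }\mathcal H_j,\ \ \mu_j+|c_L|^2<T\big\},
\end{equation}
where $j$ runs over all indices. This set is finite by (E1) and (E2). It contains the eigenvalues and thresholds $\mu_j<T$, which come from $L=V_{j,\C}$.

For $\mu_j<T$ we choose $p_j$ as in (E1) for the ball $B_{T-\mu_j}$, and set
\begin{equation}\label{eq:Psi}
P_j(\lambda)=p_j(\lambda)\overline{p_j(\bar\lambda)},\qquad\Psi_j=P_j\Phi_j .
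\end{equation}
Then $P_j$ is a product of admissible functions and $\Psi_j$ is holomorphic on $B_{T-\mu_j}$.

\subsection{The resolvent of $\Delta$}
For a function $\Phi$ on a Euclidean space of dimension $n\geq1$ we put
\[
F_\Phi(t)=\tfrac12\,t^{n/2-1}\int_S\Phi(\sqrt t\,\theta)\,d\theta\qquad(t>0),
\]
so that $\int_Vh(Q)\Phi\,d\lambda=\int_0^\infty hF_\Phi\,dt$. By (E3), for $z\notin[0,\infty)$,
\begin{equation}\label{eq:R}
R(z)=R(z)\mathbf 1_{[T,\infty)}(\Delta)+\sum_{\mu_j<T}R_j(z-\mu_j).
\end{equation}
Here $R_j(z)=-\Phi_j/z$ if $n_j=0$, and
\begin{equation}\label{eq:Rj}
R_j(z)=\int_0^{T-\mu_j}\frac{F_{\Phi_j}(t)}{t-z}\,dt\qquad\text{if }n_j\geq1 .
\end{equation}
The first term on the right of \eqref{eq:R} is holomorphic for $\Re z<T$.

\section{Analytic continuation}

\subsection{Continuation of spherical means}\label{sub:means}
Let $n=\dim V\geq1$ and $T>0$. Fix a product $P=\ell_1\cdots\ell_d$ of admissible functions $\ell_i(\lambda)=\inner{\alpha_i}\lambda-b_i$, with repetitions allowed. In this subsection and the next, flats are those of the hyperplanes $\ell_i=0$. Put
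\[
\Omega_P(T)=\{Q(c_L):|c_L|^2<T\},
\]
and note that $0\in\Omega_P(T)$. We let $\Psi$ be any holomorphic function on $B_T$ with values in a Banach space, and $\Phi=\Psi/P$.

\begin{pro}\label{pro:cont}
Let $\gamma$ be a path in $\C\setminus\Omega_P(T)$ with $\gamma(0)=t_0>0$ and $t_0+|\gamma|<T$. Then $F_\Phi$ is analytic at $t_0$ and continues along $\gamma$. There are $C,\delta>0$ and a compact set $Z\subset B_T$, independent of $\Psi$ and of $u\in[0,1]$, such that the germ obtained at $\gamma(u)$ is holomorphic and bounded by $C\sup_Z\|\Psi\|$ for $|z-\gamma(u)|<\delta$.
\end{pro}

\begin{proof}
Let $U=\{\lambda\in B_T:Q(\lambda)\notin\Omega_P(T)\}$. We first construct a smooth map $v:U\to V_\C$ such that
\begin{equation}\label{eq:v}
2\inner\lambda{v(\lambda)}=1,\qquad 2|\inner{\bar\lambda}{v(\lambda)}|\leq1,\qquad\inner{\alpha_i}{v(\lambda)}=0\ \text{ if }\ell_i(\lambda)=0 .
\end{equation}
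Let $\lambda_0\in U$ and let $L$ be the smallest flat containing $\lambda_0$. By \eqref{eq:pyth}, $|c_L|^2<T$. Hence $Q(\lambda_0)\neq Q(c_L)$ and $\pi_L\lambda_0\neq0$. Take a neighborhood of $\lambda_0$ on which $\pi_L\lambda\neq0$ and which meets only those hyperplanes that contain $L$. On it, set
\[
v_L(\lambda)=\frac{\overline{\pi_L\lambda}}{2|\pi_L\lambda|^2}.
\]
The first and third conditions in \eqref{eq:v} are clear. The second holds because $V_L$ is a real subspace, which gives
\[
2\inner{\bar\lambda}{v_L(\lambda)}=\overline{Q(\pi_L\lambda)}\big/|\pi_L\lambda|^2 .
\]
The conditions \eqref{eq:v} are convex in $v$, so a partition of unity yields $v$ on $U$.

For $\theta\in S$, let $\psi_u(\theta)$ be the solution of
\[
\frac{d\psi_u}{du}=\gamma'(u)\,v(\psi_u),\qquad\psi_0(\theta)=\sqrt{t_0}\,\theta .
\]
By \eqref{eq:v}, $Q(\psi_u)=\gamma(u)$ and $\frac d{du}|\psi_u|^2\leq|\gamma'(u)|$. The solution therefore stays in
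\[
\{\lambda:\ |\lambda|^2\leq t_0+|\gamma|,\ \ Q(\lambda)\in\gamma([0,1])\}.
\]
This is a compact subset of $U$, so the solution exists for $0\leq u\leq1$. The field $\gamma'(u)v$ is tangent to each hyperplane $\ell_i=0$, and $\psi_0(\theta)$ lies on none of them. By uniqueness of solutions, $P(\psi_u(\theta))\neq0$ for all $u$ and $\theta$.

In orthonormal coordinates, let
\[
\sigma=\frac1{2Q}\sum_{i=1}^n(-1)^{i-1}\lambda_i\,d\lambda_1\wedge\dots\wedge\widehat{d\lambda_i}\wedge\dots\wedge d\lambda_n .
\]
By compactness there is $\delta>0$ such that all the cycles
\[
\psi_{u,z}=(z/\gamma(u))^{1/2}\,\psi_u\qquad(0\leq u\leq 1,\ |z-\gamma(u)|<\delta)
\]
lie in one compact subset $Z$ of $B_T\setminus\{PQ=0\}$. The functions $F_u(z)=\int_{\psi_{u,z}}\Phi\,\sigma$ are holomorphic and obey the stated bound, and $F_0(t)=F_\Phi(t)$ for real $t$. The cycle $\psi_{u,z}$ lies on the smooth quadric $Q=z$. There $\Phi\sigma$ is a holomorphic form of top degree off $P=0$, hence closed. So for fixed $z$ the value $F_u(z)$ is locally independent of $u$, and the $F_u$ form a continuation along $\gamma$. (For $n=1$ the cycles are oriented pairs of points.)
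\end{proof}

\subsection{Local expansions}
The identities of the next lemma are proved on $(0,T)$. They persist under analytic continuation.

\begin{lem}\label{lem:ode}
For every polynomial vector field $\xi$,
\begin{equation}\label{eq:div}
F_{Q\Phi}=zF_\Phi,\qquad\frac d{dz}F_{(\xi Q)\Phi}=F_{\dv(\Phi\xi)} .
\end{equation}
Suppose that $\ell_1,\dots,\ell_d$ have a common zero, and let $c=\sum\beta_i\alpha_i$ be the center of the flat that they define. Let $\Phi=p/P$, where $p$ is a homogeneous polynomial of degree $q$ in $\lambda-c$. Put
\[
\kappa=\frac{n+q-d}2,\qquad J=\sum_i\beta_iF_{\ell_i\Phi},\qquad H=(z-Q(c))F_\Phi-J .
\]
Then
\begin{equation}\label{eq:ode}
(z-Q(c))H'=\kappa(H+J),\qquad F_\Phi=\frac{H+J}{z-Q(c)} .
\end{equation}
\end{lem}

\begin{proof}
The first identity in \eqref{eq:div} is clear. The second follows from
\[
\int_Vh(Q)\dv(\Phi\xi)\,d\lambda=-\int_Vh'(Q)(\xi Q)\Phi\,d\lambda\qquad(h\in C_c^\infty(0,T)).
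\]
Now take $\xi=\lambda-c$. Euler's identity gives $\dv(\Phi\xi)=2\kappa\Phi$. Since $\ell_i=\inner{\alpha_i}{\lambda-c}$, we have $\frac12\xi Q=Q-Q(c)-\sum\beta_i\ell_i$. So \eqref{eq:div} reads $H'=\kappa F_\Phi$.
\end{proof}

\begin{pro}\label{pro:loc}
Let $\gamma$ be a path from $t_0>0$ to $\omega$, with $t_0+|\gamma|<T$ and $\gamma(u)\notin\Omega_P(T)$ for $u<1$. Fix a determination of $\log(z-\omega)$ along the end of $\gamma$. There the continuation of $F_{\Psi/P}$ equals
\begin{equation}\label{eq:loc}
\sum_{k=0}^d\ \sum_{m\geq-2d-1}a_{m,k}(\Psi)\,(z-\omega)^{m/2}\log^k(z-\omega).
\end{equation}
The series converges on a punctured disc independent of $\Psi$. The linear maps $a_{m,k}$ are continuous for locally uniform convergence on $B_T$.
\end{pro}

\begin{proof}
Choose $\epsilon>0$ so small that $0<|z-\omega|<2\epsilon$ contains no value $Q(c_L)$, for any flat $L$. Put $x=(z-\omega)^{1/2}$. Let $\mathcal N_d$ be the space of functions
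\begin{equation}\label{eq:N}
x^{-2d-1}\sum_{k=0}^dh_k(x)\log^kx\qquad(h_k\text{ holomorphic for }|x|^2<2\epsilon).
\end{equation}
We first show, by induction on $d$, that $F_{p/P}\in\mathcal N_d$ for every polynomial $p$. The hypotheses on $\gamma$ and $\epsilon$ remain valid when factors of $P$ are deleted.

If $d=0$, then $F_p$ is $z^{n/2-1}$ times a polynomial, and lies in $\mathcal N_0$. Let $d\geq1$. If the $\ell_i$ have no common zero, then $1$ is a linear combination of them. So $p/P$ is a sum of fractions with $d-1$ factors in the denominator, and we use $\mathcal N_{d-1}\subset\mathcal N_d$. Otherwise we may assume that $p$ is homogeneous as in Lemma \ref{lem:ode}. Then $J\in\mathcal N_{d-1}$, and by \eqref{eq:ode}
\[
H=(z-Q(c))^\kappa\Big(\mathrm{const}+\kappa\int(z-Q(c))^{-\kappa-1}J\,dz\Big).
\]
We integrate term by term in $x$, which raises the degree in $\log x$ by at most one. If $Q(c)\neq\omega$, the powers of $z-Q(c)$ are holomorphic on our disc, so $H$ and $F_{p/P}$ lie in $\mathcal N_d$. If $Q(c)=\omega$, note that $2\kappa$ is an integer and $2\kappa\geq1-d$. Thus $H$ involves only integral powers $x^m$ with $m\geq-2d+1$, and $F_{p/P}=x^{-2}(H+J)$ lies in $\mathcal N_d$. This completes the induction.

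Now follow $\gamma$ up to its last point on the circle $|z-\omega|=\epsilon$, and then go $2(d+1)$ times around this circle. If $\epsilon$ is small enough, Proposition \ref{pro:cont} applies to this path. For each $x$ with $|x|^2=\epsilon$, it bounds \eqref{eq:N} for $d+1$ consecutive determinations of $\log x$. Inverting a Vandermonde matrix and using the maximum principle, we get
\[
\sup_{|x|^2\leq\epsilon}\|h_k(x)\|\leq C'\sup_Z\|p\|\qquad(0\leq k\leq d),
\]
with $C'$ and $Z$ independent of $p$. A general $\Psi$ is the locally uniform limit on $B_T$ of its Taylor polynomials. The corresponding functions $h_k$ converge uniformly for $|x|^2\leq\epsilon$, and the corresponding spherical means converge by Proposition \ref{pro:cont}. This proves \eqref{eq:loc}. The continuity follows from Cauchy's inequalities.
\end{proof}

\subsection{Continuation of the resolvent}
A \emph{$T$-path} is a path $\gamma$ with $\gamma(0)=-1$, $|\gamma|<T$ and $\gamma(u)\notin\Omega(T)$ for $u<1$.

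\begin{thm}\label{thm:main}
Let $\Gamma$ be any lattice in $G$, let $T>0$, and let $\gamma$ be a $T$-path with end point $\omega$. Then $R(z):L^2_c\to L^2_{\rm loc}$ continues analytically along $\gamma|_{[0,1)}$. Near the end of $\gamma$ it has a convergent expansion \eqref{eq:exp}. If $\omega\notin\Omega(T)$, the continuation is holomorphic at $\omega$.
\end{thm}

\begin{proof}
The path stays in the half-plane $\Re z<T$. By \eqref{eq:R} it suffices to continue $R_j$ along $\gamma_j=\gamma-\mu_j$, for $\mu_j<T$ and $n_j\geq1$. Put $T_j=T-\mu_j$ and $F=F_{\Phi_j}$. Before its end, $\gamma_j$ avoids $\Omega_{P_j}(T_j)$, and in particular $0$.

The function $F$ is analytic on $(0,T_j)$. Hence the Cauchy integral \eqref{eq:Rj} continues across this interval downwards as $R_j+2\pi\ii F$, and upwards as $R_j-2\pi\ii F$. On the interval itself, let $R_j$ denote the germ coming from above. The path passes between $\Im z\geq0$ and $\Im z<0$ finitely many times. Let $t_1,t_2,\dots$ be the points of $(0,T_j)$ where it does so before its end.

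On reaching $t_l$ the path has used a length greater than $\mu_j+t_l$. So $t_l$ plus the length of the rest of the path is less than $T_j$. By Proposition \ref{pro:cont}, $F$ has a continuation $F^{(l)}$ from $t_l$ along the rest of $\gamma_j$. The continuation of $R_j$ is therefore
\begin{equation}\label{eq:sheet}
R_j+2\pi\ii\sum_l\pm F^{(l)},
\end{equation}
with the sum over the crossings made so far.

Each $F^{(l)}$ has an expansion \eqref{eq:loc} at $\omega-\mu_j$, and is holomorphic there if $\omega\notin\Omega(T)$. The first term of \eqref{eq:sheet} extends holomorphically to the end point unless $\omega=\mu_j$. In that case write $F(t)=t^{n_j/2-1}\phi(t)$. The function $\phi$ is holomorphic near $0$, since $\Phi_j$ is and since odd monomials have mean zero on $S$. Modulo functions holomorphic at $0$, for small $\epsilon$ and $0<\arg z<2\pi$,
\begin{equation}\label{eq:threshold}
R_j(z)\equiv\phi(z)\int_0^\epsilon\frac{t^{n_j/2-1}}{t-z}\,dt\equiv
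\begin{cases}\pi\ii\,z^{n_j/2-1}\phi(z)&(n_j\text{ odd}),\\ -z^{n_j/2-1}\phi(z)\log z&(n_j\text{ even}).\end{cases}
\end{equation}
This also has the required form.
\end{proof}

\begin{rem}
Suppose that $n_j\leq2$ for all $j$, as for arithmetic lattices of $\mathbb Q$-rank two. For $n\leq2$ and polynomial $p$, the function $F_{p/P}$ is algebraic, by the residue theorem on the circle when $n=2$. By continuity, $a_{m,k}=0$ for $k\geq1$. So logarithms occur in \eqref{eq:exp} only above the thresholds $\mu_j$ with $n_j=2$. Elsewhere $R$ is meromorphic on a surface with square root branch points, as in \cite{HPP2,HPP3}.
\end{rem}

\begin{rem}
Theorem \ref{thm:main} does not assert that $\bigcup_T\Omega(T)$ is discrete in $\C$. It is discrete whenever the $|\Im c_L|$ are uniformly bounded, because $\Re Q(c_L)=|c_L|^2-2|\Im c_L|^2$.
\end{rem}

\section{The residue operators}

Call a pair $(m,k)$ \emph{singular} if $(z-\omega)^{m/2}\log^k(z-\omega)$ is not holomorphic at $\omega$. We first return to the notation of Section \ref{sub:means}.

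\begin{pro}\label{pro:jets}
In the situation of Proposition \ref{pro:loc}, let $(m,k)$ be singular. Let $\mathcal C$ be the set of centers $c\in B_T$ with $Q(c)=\omega$. There are scalar differential operators $D_c$ with constant coefficients such that, for all $\Psi$,
\[
a_{m,k}(\Psi)=\sum_{c\in\mathcal C}(D_c\Psi)(c).
\]
\end{pro}

\begin{proof}
By linearity and continuity it suffices to consider scalar polynomials. Call a polynomial vector field $\xi$ logarithmic if $P$ divides $\xi P$. Let $\mathcal I$ be the ideal of polynomials generated by $Q-\omega$ and by all $\xi Q$ with $\xi$ logarithmic.

For an expansion $F$ of the form \eqref{eq:loc}, let $\ord F$ be the least $m'$ for which some singular pair $(m',k')$ has a nonzero coefficient, and $\infty$ if there is none. Multiplying by $z-\omega$ and taking a primitive each raise $\ord$ by at least $2$. We claim that
\begin{equation}\label{eq:ord}
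\ord F_{p/P}\geq2N-2d-1\qquad(p\in\mathcal I^{2N}).
\end{equation}
For $N=0$ this is Proposition \ref{pro:loc}. An element of $\mathcal I^{2N+2}$ is a sum of terms $(Q-\omega)p_1$ and $(\xi Q)p_1$, with $p_1\in\mathcal I^{2N+1}$ and $\xi$ logarithmic. By \eqref{eq:div}, the first kind contributes $(z-\omega)F_{p_1/P}$. The second kind contributes a primitive of $F_{p_2/P}$, where
\[
p_2=\xi p_1+p_1\dv\xi-p_1\,\xi P/P\in\mathcal I^{2N}.
\]
So \eqref{eq:ord} follows by induction. In particular, $a_{m,k}$ vanishes on a power of $\mathcal I$.

Let $\lambda_0$ be a common zero of $\mathcal I$ and $L$ the smallest flat containing it. Let $P^\circ$ be the product of the $\ell_i$ with $\ell_i(\lambda_0)\neq0$. For $y\in V_L$ the field $\xi=P^\circ\partial_y$ is logarithmic, and $\xi Q=2P^\circ\inner\lambda y$. Hence $\pi_L\lambda_0=0$, that is, $\lambda_0=c_L$. The zero set of $\mathcal I$ is thus contained in the finite set $\mathcal C'$ of all centers with $Q(c)=\omega$. By the Nullstellensatz and the Chinese remainder theorem,
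\[
a_{m,k}(p)=\sum_{c\in\mathcal C'}(D_cp)(c)
\]
for suitable operators $D_c$.

Suppose that $D_c\neq0$ for some $c\notin B_T$. Choose a polynomial $p_0$ which vanishes to high order at the other points of $\mathcal C'$, and whose jet at $c$ is a monomial in $\lambda-c$ matching a term of top order of $D_c$. After scaling, $a_{m,k}(p_0q)=q(c)$ for all polynomials $q$. The polynomials $q_N=(\inner\lambda{\bar c}/|c|^2)^N$ tend to $0$ locally uniformly on $B_T$, while $q_N(c)=1$. This contradicts the continuity of $a_{m,k}$.
\end{proof}

\begin{thm}\label{thm:res}
In Theorem \ref{thm:main}, every $A_{m,k}$ with $(m,k)$ singular has finite rank. In particular this holds for the residue operators. The image of $A_{m,k}$ lies in the span of finitely many Taylor coefficients of the functions $p_jE_j$ at centers $c$ of flats of $\mathcal H_j$ such that
\[
\mu_j+Q(c)=\omega,\qquad\mu_j+|c|^2<T .
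\]
It consists of automorphic forms annihilated by a power of $\Delta-\omega$.
\end{thm}

\begin{proof}
We claim that $A_{m,k}$ is a finite linear combination of derivatives of the $\Psi_j$ at these centers. For the terms $F^{(l)}$ in \eqref{eq:sheet} this is Proposition \ref{pro:jets}. For \eqref{eq:threshold} it holds with $c=0$, since each Taylor coefficient of $\phi$ depends on a finite jet of $\Phi_j$ at $0$. For $n_j=0$ it is clear.

Put $\widetilde E_j=p_jE_j$. By \eqref{eq:Psi}, $\Psi_j(\lambda)f=(f,\widetilde E_j(\bar\lambda))_{L^2}\,\widetilde E_j(\lambda)$. By Leibniz's rule, a derivative of $\Psi_j$ at $c$ maps into the span of finitely many Taylor coefficients of $\widetilde E_j$ at $c$. These are automorphic forms. Differentiating $(\Delta-\omega)\widetilde E_j=(Q-Q(c))\widetilde E_j$ shows that those of order $N$ are annihilated by $(\Delta-\omega)^{N+1}$.
\end{proof}

\section{Resonances in the case of Chevalley groups}

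Let $\mathbf G$ be a simply connected simple Chevalley group of rank $n$. We take $G=\mathbf G(\R)$ and $\Gamma=\mathbf G(\Z)$, and let $\Delta$ act on functions. Let $\Sigma\subset V$ be the root system, $W$ its Weyl group and $\alpha_1,\dots,\alpha_n$ the simple roots. We write $\lambda_\alpha=\inner\lambda{\alpha^\vee}$, where $\alpha^\vee=2\alpha/\inner\alpha\alpha$.

\subsection{A product of factors of rank one}
Let $\mathcal S$ be the sector $-\pi/4<\arg b<0$ in $\C\setminus\{0\}$. For $b\in\mathcal S^n$ put
\[
c=\sum_ib_i\varpi_i,\qquad\ell_i(\lambda)=\lambda_{\alpha_i}-b_i,\qquad\Pi=\ell_1\cdots\ell_n .
\]
For $I\subset\{1,\dots,n\}$, let $c_I$ and $\pi_I$ be the center and the projection of the flat $\{\ell_i=0\text{ for }i\in I\}$. Define the half-plane
\[
\mathbb H_b=\{z:\Re z>\Re Q(c_I)\text{ for all proper subsets }I\}.
\]
It lies in $\Re z>0$, because $c_\emptyset=0$.

\begin{lem}\label{lem:model}
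The point $Q(c)$ lies in $\mathbb H_b$. For every polynomial $q$, the function $F_{q/\Pi}$ extends from $\mathbb H_b\cap\R$ to a holomorphic function on $\mathbb H_b\setminus\{Q(c)\}$. At $Q(c)$ it has at most a simple pole, with residue $r\,q(c)$. Here $r\neq0$ depends only on $\Sigma$.
\end{lem}

\begin{proof}
If $y\in V$ is dominant, then $y-\pi_Iy$ is dominant for the subsystem spanned by the $\alpha_i$ with $i\in I$. It is therefore a nonnegative combination of these roots. Distinct simple roots have nonpositive inner products, so $\pi_Iy$ is dominant. Hence $\inner{\pi_I\varpi_i}{\pi_I\varpi_k}\geq0$, with strict inequality if $i=k\notin I$. Since $\Re(b_ib_k)>0$, formula \eqref{eq:pyth} gives, for proper $I$,
\[
\Re\big(Q(c)-Q(c_I)\big)=\sum_{i,k}\Re(b_ib_k)\inner{\pi_I\varpi_i}{\pi_I\varpi_k}>0 .
\]

If $q$ is divisible by some $\ell_i$, only flats with proper $I$ occur for $q/\Pi$. Then $F_{q/\Pi}$ is holomorphic on $\mathbb H_b$, by Proposition \ref{pro:cont} with $T$ arbitrarily large. As $q-q(c)$ lies in the ideal generated by the $\ell_i$, we may assume that $q=1$.

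For $\Phi=1/\Pi$ we have $\kappa=0$ in Lemma \ref{lem:ode}. So $H$ is constant and $J$ is holomorphic on $\mathbb H_b$. Thus $F_{1/\Pi}$ has at most a simple pole at $Q(c)$, with residue $r(b)=H+J(Q(c))$.

The function $r(b)$ is holomorphic on $\mathcal S^n$. Indeed, the spherical means of the products $\prod_{i\in I}\ell_i^{-1}$ are holomorphic in $(b,z)$ near $\mathcal S^n\times(0,\infty)$. For proper $I$ they satisfy the linear equations \eqref{eq:ode}, whose coefficients are holomorphic on $\{(b,z):z\in\mathbb H_b\}$. By induction on $|I|$ they are holomorphic on this set. It is therefore enough to show that $r(b)$ is a nonzero constant on $e^{-\ii\pi/8}(0,\infty)^n$, which is a set of uniqueness in $\mathcal S^n$.

For such $b$ write $\ii c=a\theta_0$, where $\arg a=3\pi/8$ and $\theta_0\in S$ is strictly dominant. Then $Q(c)=-a^2$. Let $\mathcal K$ be the cone spanned by the simple coroots. It contains $\theta_0$ in its interior, and $\inner{\theta_0}\theta>0$ on $\mathcal K\cap S$. For $\lambda\in V$ we have $\Im\ell_i(\lambda)>0$, so $1/\ell_i=-\ii\int_0^\infty e^{\ii u\ell_i}du$. Hence, with a constant $k_1\neq0$ independent of $b$,
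\[
\frac1{\Pi(\lambda)}=k_1\int_{\mathcal K}e^{\ii\inner\lambda y-a\inner{\theta_0}y}\,dy .
\]
We use polar coordinates for $y$ and average $\lambda$ over the sphere of radius $\sqrt z$. The radial integral and this average together form the Fourier transform of $e^{-a'|\cdot|}$ on $V$, with $a'=a\inner{\theta_0}{y/|y|}$. This is the Poisson kernel, a positive multiple of $a'(z+a'^2)^{-(n+1)/2}$. So, for $z>0$,
\[
F_{1/\Pi}(z)=k_2\,z^{n/2-1}\int_{\mathcal K\cap S}\frac{a\inner{\theta_0}\theta\,d\theta}{(z+a^2\inner{\theta_0}\theta^2)^{(n+1)/2}},
\]
with $k_2\neq0$ independent of $b$.

Replace $\mathcal K\cap S$ by the hemisphere $\inner{\theta_0}\theta>0$. On the added part, $\inner{\theta_0}\theta^2\leq\tau$ for some $\tau<1$. Its contribution is thus holomorphic for $\Re z>\tau\Re Q(c)$, and does not change the residue. For $n\geq2$ the integral over the hemisphere is
\[
\frac{|S^{n-2}|\,a}2\int_0^1\frac{(1-u)^{(n-3)/2}\,du}{(z+a^2u)^{(n+1)/2}}=k_3\,\frac{a\,z^{-(n-1)/2}}{z+a^2},\qquad k_3=\frac{|S^{n-2}|}{n-1},
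\]
as one sees by differentiating $\big((1-u)/(z+a^2u)\big)^{(n-1)/2}$ with respect to $u$. For $n=1$ the same value holds with $k_3=1$. So $r(b)$ is the residue of $k_2k_3\,a\,z^{-1/2}(z+a^2)^{-1}$ at $z=-a^2$. There $z^{1/2}=-\ii a$, and we find $r(b)=\ii k_2k_3$.
\end{proof}

\subsection{The Eisenstein series of the Borel subgroup}
Exactly one index, say $j=0$, belongs to the Borel subgroup. We have $V_0=V$ and $\mu_0=\inner\rho\rho$. Up to a positive constant, $E_0(\lambda)=E(\ii\lambda)$, where $E(\nu)$ is the spherical Borel Eisenstein series. It satisfies $\overline{E(\bar\nu)}=E(\nu)$. Let $\Lambda(s)=\Lambda(1-s)$ be the completed Riemann zeta function, with poles at $0$ and $1$, and put
\[
E^*(\nu)=\prod_{\alpha>0}\Lambda(1+\nu_\alpha)\cdot E(\nu).
\]
By the formula of Gindikin--Karpelevich and Langlands \cite{La66}, the constant term of $E^*(\nu)$ is
\begin{equation}\label{eq:ct}
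\sum_{w\in W}\ \prod_{\alpha>0}\Lambda\big(1+(w\nu)_\alpha\big)\,e^{w\nu+\rho}.
\end{equation}
The functional equations say that $E^*$ is $W$-invariant. A Borel Eisenstein series has the same singularities as its constant term \cite[IV.1]{MW}. So $E^*$ is holomorphic wherever no $\nu_\alpha$ lies in $\{0,\pm1\}$.

For a $W$-invariant polynomial $p$, let $\mathbf D_p$ be the invariant differential operator on $G/K$ with $\mathbf D_pE_0(\lambda)=p(\lambda)E_0(\lambda)$. We take the bases defining the $E_j$ to consist of joint eigenfunctions of the invariant differential operators of the Levi quotients. Then $V_j\subset V$ is the orthogonal complement of the root system $\Sigma_j$ of the Levi subgroup, and $\Sigma_j\neq\emptyset$ for $j\neq0$. There are parameters $\eta_j\in(V_j^\perp)_\C$, with $\eta_0=0$, such that $\mathbf D_pE_j(\lambda)=p(\eta_j+\lambda)E_j(\lambda)$. The inducing eigenfunctions are square integrable, so $\bar\eta_j\in W(\Sigma_j)\eta_j$. Taking adjoints for real $\lambda$, and then continuing in $\lambda$, we obtain
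\begin{equation}\label{eq:mult}
\Phi_j(\lambda)\mathbf D_pf=p(\eta_j+\lambda)\,\Phi_j(\lambda)f\qquad(f\in C_c^\infty(Y)).
\end{equation}

Now let $s_1,\dots,s_n$ be zeros of $\Lambda$ in the upper half-plane. They need not be distinct or simple. Since $0<\Re s_i<1<\Im s_i$, the numbers $b_i=-\ii s_i$ lie in $\mathcal S$. We use $c$ and $\Pi$ for this $b$, and put $\nu=\ii c=\sum s_i\varpi_i$.

\begin{lem}\label{lem:eis}
Near the orbit $Wc$ we have $\Phi_0=\Theta/\mathcal L$, where $\Theta$ and
\[
\mathcal L(\lambda)=\prod_{\alpha\in\Sigma}\Lambda(1+\ii\lambda_\alpha)
\]
are holomorphic and $W$-invariant. The quotient $\mathcal L/\Pi$ is holomorphic at $c$. The operator $\Theta(c)$ maps $C_c^\infty(Y)$ onto $\C E^*(\nu)\neq0$. For $j\neq0$, the set $\eta_j+V_{j,\C}$ does not meet $Wc$.
\end{lem}

\begin{proof}
The sector $\mathcal S$ is a convex cone, so $c_\alpha\in\mathcal S$ for all $\alpha>0$. In particular $c$ is regular and no $\nu_\alpha$ is real. The formula for $\Phi_0$ holds with $\Theta(\lambda)f$ a positive multiple of $E^*(\ii\lambda)\int_YfE^*(-\ii\lambda)$. The factor of $\mathcal L$ with $\alpha=-\alpha_i$ takes the value $\Lambda(1-s_i)=0$ on $\ell_i=0$, so $\Pi$ divides $\mathcal L$ near $c$.

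The exponentials in \eqref{eq:ct} are distinct. The coefficient with $w=1$ is not zero, because $\Re\nu_\alpha>0$ for $\alpha>0$. So $E^*(\nu)\neq0$. The same argument with the longest element of $W$ gives $E^*(-\nu)\neq0$.

Finally, suppose that $\eta_j+\lambda\in Wc$ with $j\neq0$ and $\lambda\in V_{j,\C}$. Then the nonempty set $\{(\eta_j)_\alpha:\alpha\in\Sigma_j\}$ lies in $\mathcal S\cup(-\mathcal S)$. It is stable under complex conjugation. But $\mathcal S\cup(-\mathcal S)$ is disjoint from its conjugate.
\end{proof}

\subsection{Existence of resonances}
Put
\[
\omega=\inner\rho\rho-\inner\nu\nu=\mu_0+Q(c).
\]
Since $\inner{\varpi_i}{\varpi_k}\geq0$ and $-\pi/2<\arg(b_ib_k)<0$, we have $\Re\omega>\mu_0$ and $\Im\omega<0$. Call a $T$-path to $\omega$ \emph{direct} if it stays in $\Im z\geq0$ until it reaches a real point $t\geq\Re\omega$, and afterwards stays in $\{\Re z\geq\Re\omega,\ \Im z<0\}$. Such paths exist for all large $T$, because $\Omega(T)$ is finite.

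\begin{thm}\label{thm:zeta}
Let $s_1,\dots,s_n$ be any zeros of the Riemann zeta function in the upper half-plane, and $\nu=\sum s_i\varpi_i$. Let $T>\inner\rho\rho+|\nu|^2$. Then $\omega=\inner\rho\rho-\inner\nu\nu$ is a resonance of $\mathbf G(\Z)\backslash G/K$ at the end of every direct $T$-path. The image of the residue operator $A_{-2,0}$ contains the nonzero automorphic form $E^*(\nu)$.
\end{thm}

\begin{proof}
The path passes to the lower half-plane once, at $t>\mu_0$. By \eqref{eq:sheet} and Proposition \ref{pro:jets},
\begin{equation}\label{eq:A}
A_{-2,0}=2\pi\ii\sum_{j}\sum_{c'\in\mathcal C_j}(D_{j,c'}\Psi_j)(c').
\end{equation}
Here $j$ runs over the indices with $\mu_j<t$ and $n_j\geq1$, which include $0$. The finite sets $\mathcal C_j$ and the operators $D_{j,c'}$ do not depend on the numerators $\Psi_j$. Let $N$ exceed the orders of all these operators.

The orbit $Wc$ lies in $B_{T-\mu_0}$. Since $\Psi_0=P_0\Theta/\mathcal L$ is holomorphic and $\Theta(c)\neq0$, the function $P_0/\mathcal L$ is holomorphic near $Wc$. Hence, for each $w\in W$,
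\[
P^w=P_0/(\Pi\circ w^{-1})
\]
is a polynomial, and $wc\in\mathcal C_0$. Spherical means are invariant under $W$. The part of the path after $t$, translated by $-\mu_0$, lies in $\mathbb H_b$. So Lemma \ref{lem:model} shows that, for $P=P_0$,
\[
a_{-2,0}(P^wq)=r\,q(wc)
\]
for all polynomials $q$. The jets of $q$ at the points of $\mathcal C_0$ can be prescribed independently. It follows that
\begin{equation}\label{eq:Dw}
D_{0,wc}(P^wq)(wc)=r\,q(wc)
\end{equation}
for every holomorphic germ $q$ at $wc$, scalar or operator valued.

We now cancel all other contributions to \eqref{eq:A}. Let $\mathcal X$ be the union of the $W$-orbits of the points $\eta_j+c'$ occurring there. Choose a polynomial which has the same $N$-jet at $c$ as $\mathcal L/\Pi$, and zero $N$-jet at the other points of $\mathcal X$. Let $p$ be the sum of its $W$-translates. Since $c$ is regular, $p$ has the same $N$-jet at $c$ as $\mathcal L/\Pi$, and zero $N$-jet on $\mathcal X\setminus Wc$.

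By \eqref{eq:mult}, the operator $A_{-2,0}\mathbf D_p$ on $C_c^\infty(Y)$ is given by \eqref{eq:A} with $\Psi_j(\lambda)$ replaced by $p(\eta_j+\lambda)\Psi_j(\lambda)$. By the last assertion of Lemma \ref{lem:eis}, only the terms with $j=0$ and $c'\in Wc$ remain. At $wc$, the function $p\Psi_0=p\,(P_0/\mathcal L)\,\Theta$ has the same $N$-jet as $P^w\Theta$. So \eqref{eq:Dw} gives
\[
A_{-2,0}\mathbf D_p=2\pi\ii\,r\sum_{w\in W}\Theta(wc)=2\pi\ii\,r\,|W|\,\Theta(c).
\]
As $r\neq0$, the theorem follows from Lemma \ref{lem:eis}.
\end{proof}

\begin{cor}
Let $\Gamma$ have finite index in $\mathbf G(\Z)$. Then all the numbers $\omega$ of Theorem \ref{thm:zeta} are resonances of $\Gamma\backslash G/K$. Count each of them with the rank of $A_{-2,0}$ along a direct $T$-path, with $T$ large. There is $C>0$ such that, for large $x$, at least $C(x\log x)^n$ of them satisfy $|\omega|\leq x^2$.
\end{cor}

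\begin{proof}
Pull-back to a finite cover intertwines the resolvents, and hence their continuations. This reduces both statements to $\Gamma=\mathbf G(\Z)$. The real part of $\nu$ is strictly dominant, so different tuples $(s_1,\dots,s_n)$ give different orbits $W\nu$. The corresponding forms $E^*(\nu)$ have different joint eigenvalues and are linearly independent. By Selberg's theorem \cite[Ch.~X]{Ti}, the number of distinct zeros with $0<\Im s\leq x$ is at least a constant times $x\log x$. For tuples of such zeros, $|\omega|=O(x^2)$.
\end{proof}

\end{document}
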